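\documentclass[reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\def\R{{\mathbb R}}
\def\bP{{\mathbb P}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cK{{\mathcal K}}
\def\cR{{\mathcal R}}
\def\tX{\widetilde X}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\begin{document}

\parskip=8pt

\title[Sharpness of the Beale-Kato-Majda estimate]
{Sharpness of the double exponential Beale-Kato-Majda estimate
for the 3D incompressible Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the double exponential Beale-Kato-Majda estimate is attained in
$H^s(\R^3)$ for $\frac52<s<3$. We give an explicit initial velocity whose Euler
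evolution blows up at a finite time $T^*$, in such a way that
$\log\log\|u(t)\|_{H^s}$, $\int_0^t\|\omega\|_{L^\infty}d\tau$ and
$|\log(T^*-t)|^{1/2}$ are comparable as $t\to T^*$. For this range of $s$, this
answers a question stated by T. Chen and N. Pavlovi\'c.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the optimality of the Beale-Kato-Majda estimate. The setting is
the Cauchy problem
\begin{align}
 &\partial_tu+(u\cdot\nabla)u+\nabla P=0, \label{euler}\\
 &\nabla\cdot u=0,\\
 &u(\cdot,0)=u_0 \label{euler-id}
\end{align}
for the velocity $u$ and the pressure $P$ of an ideal fluid filling $\R^3$. We write
$\omega=\nabla\times u$ for the vorticity. The following classical result is due to
Beale, Kato and Majda \cite{BKM}, and to Kato and Ponce \cite{KP} for real $s$.

\begin{theorem}\label{thm-bkm}
Let $s>\frac52$, and let $u_0\in H^s(\R^3)$ be divergence free. Then
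\eqref{euler}--\eqref{euler-id} has a unique maximal solution
$u\in C([0,T^*);H^s)\cap C^1([0,T^*);H^{s-1})$, which depends continuously on $u_0$
on compact subintervals of $[0,T^*)$. For every finite $T$ and $t<\min\{T,T^*\}$,
\begin{equation}\label{eq-bkm}
 \|u(t)\|_{H^s}\le\exp\Big(C_0\exp\Big(C\int_0^t\|\omega(\tau)\|_{L^\infty}\,d\tau\Big)\Big),
\end{equation}
where $C$ depends on $s$, and $C_0$ on $s$, $T$ and $\|u_0\|_{H^s}$. If $T^*<\infty$,
then $\int_0^{T^*}\|\omega(\tau)\|_{L^\infty}d\tau=\infty$.
\end{theorem}

One exponential in \eqref{eq-bkm} comes from the energy inequality, in which the
growth rate of $\|u\|_{H^s}$ is $\|\nabla u\|_{L^\infty}$. The other appears because
$\|\nabla u\|_{L^\infty}$ may exceed $\|\omega\|_{L^\infty}$ by a factor
$\log\|u\|_{H^s}$. A single exponential suffices if $\|\omega\|_{L^\infty}$ is
replaced by a stronger quantity. Ponce \cite{Po} used the deformation tensor for this
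purpose. Chen and Pavlovi\'c \cite{CP} used a length scale introduced by Constantin
\cite{Co}, and they stated the sharpness of \eqref{eq-bkm} itself as an open question.

The analogous question in two dimensions has a positive answer in the presence of a
boundary, by the work of Kiselev and \v Sver\'ak \cite{KS}; see also \cite{Zl}.
Without a boundary, Denisov \cite{De} obtained fast growth on finite time intervals,
and X. Chen and Z. Zhang \cite{CZ} recently obtained double exponential growth for a
solution on $\R^2$ with infinite energy and unbounded velocity gradient. As noted in
\cite{CZ}, the planar problem is open for finite energy.

In three dimensions, singularities are now known to form. Elgindi \cite{El} proved
this for $C^{1,\alpha}$ data with small $\alpha$. A multiscale construction was given
in \cite{CMZ}, and all $\alpha<\frac13$ were reached in \cite{Sh,Ch,BC}. Blowup from
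smooth data was established in \cite{OA}; see also \cite{Zh,ABC}. These results do not
decide the sharpness of \eqref{eq-bkm}. At a self-similar singularity, for instance,
$\int_0^t\|\omega\|_{L^\infty}d\tau$ grows like $|\log(T^*-t)|$ and the H\"older norms
grow like powers of $(T^*-t)^{-1}$, so only one exponential is seen.

Our main result is that both exponentials occur.

\begin{theorem}\label{thm-main-1}
Let $\frac52<s<3$ and $0<\alpha<1$. There is a divergence free
$u_0\in H^s(\R^3)\cap C^{1,\alpha}(\R^3)$, smooth away from the origin and with
compactly supported vorticity, such that $T^*<\infty$ and, for some $c>0$,
\begin{equation}\label{eq-main}
 \|u(t)\|_{H^s}\ge\exp\Big(\exp\Big(c\int_0^t\|\omega(\tau)\|_{L^\infty}\,d\tau\Big)\Big)
\end{equation}
for all $t$ sufficiently close to $T^*$.
\end{theorem}

We know of no earlier finite energy solution, in a domain without boundary, that
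attains \eqref{eq-bkm}. By approximation, the a priori estimate \eqref{eq-bkm} cannot
be improved for smooth solutions either.

\begin{corollary}\label{cor-smooth}
Let $\frac52<s<3$. There are $c,T_0>0$ such that for every large $A$ one can find
$T\le T_0$ and a solution $u\in\bigcap_kC([0,T];H^k(\R^3))$ with
\[
 \|u(0)\|_{H^s}\le1,\qquad \int_0^T\|\omega(\tau)\|_{L^\infty}\,d\tau\le A,\qquad
 \|u(T)\|_{H^s}\ge\exp(e^{cA}).
\]
\end{corollary}

Our second theorem concerns blowup rates. It is shown in \cite{CP} that
$\|u(t)\|_{H^s}\gtrsim(T^*-t)^{-2s/5}$ near any singularity. For the vorticity,
Ingimarson and Kukavica \cite{IK} proved that
$\int_0^t\|\omega\|_{L^\infty}d\tau\gtrsim\log|\log(T^*-t)|$, while scaling suggests
the rate $|\log(T^*-t)|$. The rate suggested by scaling is not a lower bound.

\begin{theorem}\label{thm-main-2}
For the solution in Theorem \ref{thm-main-1}, there is a constant $C$ such that
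\begin{equation}\label{eq-rate}
 \frac1C\,|\log(T^*-t)|^{\frac12}\le\int_0^t\|\omega(\tau)\|_{L^\infty}\,d\tau
 \le C\,|\log(T^*-t)|^{\frac12}
\end{equation}
for all $t$ sufficiently close to $T^*$. In particular,
$\liminf_{t\to T^*}(T^*-t)\|\omega(t)\|_{L^\infty}=0$.
\end{theorem}

The proofs use none of the blowup results quoted above. They proceed in three steps.

\begin{enumerate}
\item[{\bf Step 1}] We cut off the Bahouri-Chemin vorticity $-\sgn(xy)$ \cite{BCh} so
that it occupies about $L$ dyadic scales, and extend it to a long column in the
$z$-direction. A column of amplitude $a$ induces on its axis a planar strain of size
$La$. We choose the cutoffs so that, in logarithmic coordinates, the column is
stationary to leading order as $L\to\infty$.

\item[{\bf Step 2}] We show that the column persists in three dimensions as long as
$\int a\,dt\le K$, where $K$ is an arbitrarily large constant. In this time the fluid
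on the axis can be stretched by about $e^{KL}$, and Gronwall's inequality would allow
errors to grow just as much. However, each particle of the column passes the
hyperbolic point only once. A weighted $L^m$ estimate uses this to bound the growth of
the transverse vorticity by $e^{CL}$, with $C$ independent of $K$.

\item[{\bf Step 3}] The stretching turns a tiny seed of vorticity, placed near the
center of the column and perpendicular to it, into a new column with $ML$ scales.
The process then repeats. Each generation adds a bounded amount to
$\int\|\omega\|_{L^\infty}dt$ and multiplies our lower bound for $\log\|u\|_{H^s}$
by $M$.
\end{enumerate}

Several ingredients have precedents. The logarithmic strain of odd-odd vorticity is
the basis of \cite{De,KS,BL}, and logarithmic coordinates were used for a model of
hyperbolic flow in \cite{KT}. Jeong and Yoneda \cite{JY} used a smoothed
Bahouri-Chemin vortex to stretch a perpendicular small-scale vortex, and a hierarchy
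of three scales was studied in \cite{JNY}. Blowup through infinitely many layers, each
amplified by the previous ones, is an idea of C\'ordoba and Mart\'inez-Zoroa
\cite{CM}, developed in \cite{CMZ,OA}. What is new here is a layer that reproduces the
logarithmic strain on a geometrically growing number of scales, together with the
stability estimate of Step 2.

Our construction does not reach $s\ge3$, which is the range originally treated in
\cite{BKM}. Our seeds have amplitude about $e^{-ML}$, and two of their three widths
are about $e^{-ML}$ as well, which makes $H^3$ the threshold. We leave open whether
\eqref{eq-bkm} is sharp for $s\ge3$, and whether it can be attained by a single
smooth solution of finite energy.

\section{Stability of a single vortex column}\label{sec-column}

In this section, points are denoted by $X=(x,y,z)=(X_1,X_2,X_3)$. We call a vector
field $u$ {\em symmetric} if each component $u_i$ is odd in $X_i$ and even in the
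other two variables. Then $\nabla u(0)$ is diagonal, and $u_i$ and $\partial_ju_i$,
$j\ne i$, vanish on $\{X_i=0\}$. We write $\cB=\nabla\times(-\Delta)^{-1}$ for the
Biot-Savart operator and $[\,\cdot\,]_\beta$ for the H\"older seminorm of order $\beta$.

We need two standard bounds for the operators $\cR=\partial_i\partial_j\Delta^{-1}$. If
$\varphi$ is supported in the unit ball and $0<\varrho<\frac12$, then splitting the
kernel at radius $\varrho$ gives
\begin{equation}\label{eq-log}
 \|\cR\varphi\|_{L^\infty}\le C\,|\log\varrho|\,\|\varphi\|_{L^\infty}
 +C\varrho^{\frac14}[\varphi]_{\frac14}.
\end{equation}
Moreover, for $1<m<\infty$ the weight $|x|^{m-2}$ belongs to the Muckenhoupt class
$A_m(\R^3)$, because $-1<m-2<m-1$. Calder\'on-Zygmund operators are bounded on $L^m$
with any $A_m$ weight \cite{CF}, so
\begin{equation}\label{eq-weight}
 \big\||x|^{1-\frac2m}\cR\varphi\big\|_{L^m}\le C_m\big\||x|^{1-\frac2m}\varphi\big\|_{L^m}.
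\end{equation}

We now describe the column. Its parameters are $M\ge100$ and $L$, where $L$ is always
assumed to be sufficiently large in terms of $M$. Constants $C$ are absolute, and
constants $C_M$ depend only on $M$. We set
\[
 K=2M^2,\qquad \ell=L^{\frac14},\qquad r=e^{-(M+10)L},\qquad E=\diag(-1,1,0),
\]
and we use the logarithmic coordinates
\[
 p=\frac1L\log\frac r{|x|},\qquad q=\frac1L\log\frac r{|y|},\qquad
 w=\frac1L\log\frac{e^{-10L}}{|z|},
\]
which take values in $(-\infty,\infty]$. Fix $g\in C_c^\infty((1,2))$ with
$0\le g\le2$ and $\int g=\frac\pi2$. Fix a smooth $h:\R\to[0,1]$ with $h=0$ on
$(-\infty,0]$ and $h=1$ on $[1,\infty)$. Let
\[
 f(p,q)=g\Big(\frac{p+q}2\Big)h(p)h(q),\qquad S(\rho)=\frac2\pi\int_{-\infty}^\rho g .
\]
Thus $f$ is supported in $\{p,q\ge0,\ p+q\le4\}$ and $f(\rho,\rho)=g(\rho)$, while
$S=0$ on $(-\infty,1]$ and $S=1$ on $[2,\infty)$. The potential, the vorticity and the
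strain of the model column are
\begin{align*}
 \Phi(X)&=\sgn(x)\,|y|\,f(p,q)\,h(w),\\
 \Omega(X)&=-\sgn(xy)\,f(p,q)\,h(w),\\
 \Sigma(X)&=L\,S(\min\{p,q\})\,h(w).
\end{align*}
Both $\Phi$ and $\Omega$ belong to $C_c^\infty(\R^3)$, and $0\le\Sigma\le L=\Sigma(0)$.
Differentiation gives
\begin{equation}\label{eq-Phi}
 |\partial_y\Phi+\Omega|\le\frac CL,\qquad |\partial_z\Phi|\le e^{-(M-1)L}.
\end{equation}
If $X'$ is obtained from $X$ by multiplying each coordinate by a factor in
$[e^{-\theta},e^\theta]$, then
\begin{equation}\label{eq-slow}
 L\,|\Omega(X')-\Omega(X)|+|\Sigma(X')-\Sigma(X)|\le C\theta .
\end{equation}

The following lemma identifies the velocity gradient induced by the model. It is
related to the key lemma of \cite{KS}, and we prove it in the Appendix.

\begin{lemma}\label{lm-model}
We have $\|\nabla\cB(\Omega e_z)-\Sigma E\|_{L^\infty}\le C$.
\end{lemma}

Next, we place the column in an ambient flow that is almost linear. Let $0<T\le K$,
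and let $a,b\in C^1([0,T])$ be positive. We define
\[
 \Lambda(t)=\diag\Big(-\frac{\dot a}a-\frac{\dot b}b,\ \frac{\dot b}b,\ \frac{\dot a}a\Big),
 \qquad \tX=(\tilde x,\tilde y,\tilde z)=\Big(abx,\ \frac yb,\ \frac za\Big).
\]
The map $X\mapsto\tX$ preserves volume, and $\tX$ is constant along the flow of the
linear field $\Lambda(t)X$. The function $a$ will be the amplitude of the column. The
{\em activation time} $t_*$ is the first time at which $a\ge L^{-2}$, with
$t_*=\infty$ if there is none.

Let $u\in C([0,T];H^{11/4})$ be symmetric and divergence free, and let
$\omega\in C([0,T];H^{7/4})$ solve
\begin{equation}\label{eq-vort}
 \partial_t\omega+(u\cdot\nabla)\omega=(\omega\cdot\nabla)u,\qquad
 \omega(0)=\nabla\times(\phi\,e_x),\qquad \phi=ab\,\Phi(\tX)\big|_{t=0}.
\end{equation}
In this section, $\omega$ need not be the whole vorticity of $u$. We put $v=\cB\omega$
and $W=u-v$. Both fields are symmetric. Our hypotheses are the following.
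\begin{enumerate}
\item[(H1)] $e^{-ML}\le a(0)\le1$ and $e^{-L}\le b(0)\le1$. Moreover,
$\dot a/a\ge-1/K$ and $\dot b/b\ge-1/K$.
\item[(H2)] $a,b\le e^\ell$ and $\int_0^Ta\,dt\le K$. Moreover, $b(t)\ge e^{-\ell}$ for
$t\ge t_*$.
\item[(H3)] On the shell $\cA=\{e^{-2ML}\le|X|\le e^{-5L}\}$, the field $W$ is $C^2$ in
space, with $|\nabla W-\Lambda|\le e^{-L}$ and $|\nabla^2W|\le e^{3L}$.
\end{enumerate}
Since $T\le K$, (H1) implies that $a$ and $b$ never decrease by more than a factor $e$.

\begin{proposition}\label{prop-column}
Assume {\rm(H1)--(H3)}. Then the following hold on $[0,T]$.
\begin{enumerate}
\item[(i)] $\supp\omega\subset\{e^{-(M+17)L}\le|X|\le e^{-7L}\}$, and
$\|\omega\|_{L^\infty}\le4a+e^{-L}$.
\item[(ii)] $\nabla v(0,t)=\diag(-\mu-\nu,\mu,\nu)$, where
\[
 |\mu-La|\le L^{\frac12}a+L^{-\frac12},\qquad |\nu|\le e^{-L}.
\]
\item[(iii)] There is a point $X_0$ with $|X_0|\le r$ such that
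$|\omega(X_0,t)|\ge a(t)$ for $t\ge t_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
We write $\omega=(\eta,\zeta)$ with $\eta=(\omega_x,\omega_y)$, and we use the subscript
$\perp$ for the $(x,y)$ components of other vectors. Let
\[
 \sigma(X,t)=a(t)\Sigma(\tX),\qquad \epsilon(t)=\|\nabla v-\sigma E\|_{L^\infty},\qquad
 I(t)=\int_0^t\epsilon\,d\tau .
\]
We assume that, on some interval $[0,T']$,
\begin{equation}\label{eq-boot}
 \|\eta\|_{L^\infty}\le e^{-(M-11)L},\qquad \|\zeta\|_{L^\infty}\le4a,\qquad I\le L^{\frac12},
\end{equation}
and we prove that these inequalities are then strict. They are strict at $t=0$, since
\eqref{eq-Phi} gives
\begin{equation}\label{eq-init}
 |\eta(X,0)|\le e^{-(M-1)L},\qquad
 \Big|\frac{\zeta(X,0)}{a(0)}-\Omega(\tX)\Big|\le\frac CL .
\end{equation}
By continuity, \eqref{eq-boot} and everything derived from it will hold on $[0,T]$.
We abbreviate $\kappa=\epsilon+a+e^{-L}$, so that $\int_0^t\kappa\le I(t)+2K\le2L^{1/2}$.

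{\em 1. Trajectories.} Consider the three quantities
\[
 J=(J_1,J_2,J_3)=\big(p+q,\ \min\{p,q,1\},\ \min\{w,1\}\big),
\]
and the sets $\cK_\theta=\{J_1\le4+\theta,\ J_2\ge-\theta,\ J_3\ge-\theta\}$. The functions
$\Phi$ and $\Omega$ are supported in $\cK_0$. On the support of $f$ we have
$\max\{p,q\}\ge1$, and therefore
\begin{equation}\label{eq-OmJ}
 \Omega=-\sgn(xy)\,g(J_1/2)\,h(J_2)\,h(J_3).
\end{equation}

Suppose that $\tX\in\cK_{1/2}$. Then $re^{-5L}\le|\tilde x|,|\tilde y|\le re^{L/2}$ and
$|\tilde z|\le e^{-19L/2}$. Since $e^{-ML-1}\le a\le e^\ell$ and
$e^{-L-1}\le b\le e^\ell$, we get
\begin{equation}\label{eq-box}
\begin{gathered}
 \min\{|x|,|y|\}\ge re^{-7L},\qquad |X|\le e^{-7L},\\
 a(|x|+|y|)\le re^{2L},\qquad |z|\le ae^{-9L}.
\end{gathered}
\end{equation}
Hence the three segments joining $X$ to its projections on the coordinate planes lie
in $\cA$. Integrating along them and using symmetry, we find
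\begin{equation}\label{eq-offdiag}
 |\partial_jW_i(X)|\le e^{3L}|X_i|\qquad(j\ne i).
\end{equation}
Likewise, $u_i(X)/X_i$ is the mean of $\partial_iu_i$ over the $i$-th segment. On $\cA$
we have
\begin{equation}\label{eq-gradu}
 \nabla u=\Lambda+\sigma E+O(\kappa).
\end{equation}
By \eqref{eq-slow}, the mean of $\sigma$ over each segment differs from $\sigma(X,t)$ by
at most $Ca\int_0^1|\log\theta|\,d\theta=Ca$. Therefore
$u_i/X_i=\Lambda_{ii}+\sigma E_{ii}+O(\kappa)$.

Now let $X(t)$ be a trajectory of $u$, and evaluate $p,q,w$ and $J$ at $\tX(t)$. As long
as $\tX(t)\in\cK_{1/2}$, we obtain
\begin{equation}\label{eq-traj}
 L\dot p=\sigma+O(\kappa),\qquad L\dot q=-\sigma+O(\kappa),\qquad L\dot w=O(\kappa).
\end{equation}
(On the invariant plane $z=0$, the last equation is replaced by $J_3\equiv1$.) Since
$\sigma=0$ whenever $\min\{p,q\}\le1$, it follows that $|\dot J|\le C\kappa/L$ almost
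everywhere. Thus $J$ varies by $O(L^{-1/2})$. By continuity, forward and backward in
time, a trajectory with $\tX\in\cK_0$ at some time has $\tX\in\cK_{1/2}$ at all times in
$[0,T']$.

This has two consequences. First, \eqref{eq-box} holds on $\supp\omega(t)$, which proves
the first part of (i). Second, by \eqref{eq-OmJ}, every trajectory satisfies
\begin{equation}\label{eq-steady}
 |\Omega(\tX(t))-\Omega(\tX(0))|\le C\,\frac{I(t)+K}L .
\end{equation}
Indeed, both terms on the left vanish if $\tX$ never meets $\cK_0$.

{\em 2. A rough bound on derivatives.} By (H1) and (H2), $\int_0^T|\Lambda|\,dt\le C_ML$.
So \eqref{eq-gradu} gives $\int_0^{T'}\|\nabla u\|_{L^\infty(\supp\omega)}\,dt\le C_ML$.
Differentiating \eqref{eq-vort}, and using (H3) and
$\|\nabla^2v\|_{L^4}\le C\|\nabla\omega\|_{L^4}$, we get
\[
 \frac d{dt}\|\nabla\omega\|_{L^4}\le
 C\big(\|\nabla u\|_{L^\infty(\supp\omega)}+\|\omega\|_{L^\infty}\big)\|\nabla\omega\|_{L^4}
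 +Ce^{3L}\|\omega\|_{L^\infty}.
\]
Initially $\|\nabla\omega\|_{L^4}\le e^{C_ML}$. The inequalities of Gronwall and Morrey
then give $[\omega]_{1/4}\le e^{C_ML}$, and the same bound holds for $[a\Omega]_{1/4}$.
We fix $\varrho=e^{-C_ML}$, with $C_M$ so large that
\begin{equation}\label{eq-varrho}
 \varrho^{\frac14}\big([\omega]_{\frac14}+[a\Omega]_{\frac14}\big)\le e^{-2ML}.
\end{equation}
Then \eqref{eq-log} yields
\begin{equation}\label{eq-cz}
 \|\cR\varphi\|_{L^\infty}\le C_ML\|\varphi\|_{L^\infty}+e^{-ML}
 \qquad\text{for }\varphi\in\{\omega,\ \eta,\ \omega-a\Omega e_z\}.
\end{equation}
Since $\omega$ is divergence free, we have $\nabla\times v=\omega$, and so
\begin{equation}\label{eq-vz}
 v_z=(-\Delta)^{-1}(\partial_x\omega_y-\partial_y\omega_x),\qquad
 \partial_zv_\perp=\nabla_\perp v_z+(\omega_y,-\omega_x).
\end{equation}
Thus $\nabla v_z$ and $\partial_zv_\perp$ depend only on $\eta$. In particular,
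\begin{equation}\label{eq-vzbd}
 \|\nabla v_z\|_{L^\infty}\le e^{-(M-12)L}.
\end{equation}

{\em 3. The transverse vorticity.} Choose $m\ge4K$ so large that
$\varrho^{-3/m}\le e^{L/2}$. This choice depends only on $M$. With
$D_t=\partial_t+u\cdot\nabla$, we have
\[
 D_t\eta=(\eta\cdot\nabla_\perp)u_\perp+\zeta\,\partial_zu_\perp .
\]
By (H1), $\max\{\Lambda_{11},\Lambda_{22}\}\le\dot b/b+3/K$. By \eqref{eq-gradu}, the first
term on the right therefore increases $|\eta|$ at a rate at most
$\dot b/b+3/K+\sigma+C\kappa$. On the other hand, \eqref{eq-traj} says that
$D_t\log|\tilde x|=-\sigma+O(\kappa)$. So the large term $\sigma$ almost cancels in the
evolution of
\[
 Z=|\tilde x/r|^{1-\frac2m}\,|\eta| .
\]
Precisely, on $\supp\omega$,
\[
 D_tZ\le\Big(\frac{\dot b}b+\frac3K+\frac{2La}m+C\kappa\Big)Z
 +4a\,|\tilde x/r|^{1-\frac2m}\big(|\partial_zv_\perp|+|\partial_zW_\perp|\big).
\]
By \eqref{eq-vz} and \eqref{eq-weight}, the term containing $\partial_zv_\perp$ has $L^m$
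norm at most $C_Ma\|Z\|_{L^m}$. By \eqref{eq-offdiag} and \eqref{eq-box}, the term
containing $\partial_zW_\perp$ is at most $4e^{L/2}re^{5L}\le e^{-ML}$, on a set of volume
less than one. The flow preserves volume, so
\[
 \frac d{dt}\|Z\|_{L^m}\le\Big(\frac{\dot b}b+\frac3K+\frac{2La}m+C_M\kappa\Big)\|Z\|_{L^m}+e^{-ML}.
\]
The integral of the bracket over any subinterval of $[0,T']$ is at most
\[
 (L+\ell+1)+3+\tfrac12L+C_ML^{\frac12}\le2L .
\]
Together with \eqref{eq-init}, this gives $\|Z\|_{L^m}\le e^{-(M-4)L}$. Since
$|\tilde x/r|\ge e^{-5L}$ on $\supp\omega$, we deduce $\|\eta\|_{L^m}\le e^{-(M-9)L}$.
Averaging over balls of radius $\varrho$ and using \eqref{eq-varrho}, we arrive at
\[
 \|\eta\|_{L^\infty}\le C\varrho^{-\frac3m}\|\eta\|_{L^m}+\varrho^{\frac14}[\eta]_{\frac14}
 \le e^{-(M-10)L}.
\]
This improves the first inequality in \eqref{eq-boot}.

{\em 4. The axial vorticity.} We have
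\[
 D_t\frac\zeta a=\Big(\partial_zu_z-\frac{\dot a}a\Big)\frac\zeta a
 +\frac{\eta\cdot\nabla_\perp u_z}a .
\]
On $\supp\omega$, the bracket is bounded by $2e^{-L}$, by (H3) and \eqref{eq-vzbd}. There we
also have $|\nabla_\perp W_z|\le a$, by \eqref{eq-offdiag} and \eqref{eq-box}. Since
$a\ge e^{-ML-1}$, the last term is bounded by $e^{-(M-11)L}(e^{12L+1}+1)\le e^{-L}$. Hence
$\zeta/a$ changes by at most $9Ke^{-L}$ along any trajectory. Combining this with
\eqref{eq-init} and \eqref{eq-steady}, we obtain
\begin{equation}\label{eq-zeta}
 \Big|\frac{\zeta(X,t)}{a(t)}-\Omega(\tX)\Big|\le C\,\frac{I(t)+K}L
 \qquad\text{for all }X\in\R^3 .
\end{equation}
In particular $\|\zeta\|_{L^\infty}\le3a$, which improves the second inequality in
\eqref{eq-boot}.

{\em 5. The velocity gradient.} For $t<t_*$ we have $a\le L^{-2}$. Then
$\sigma\le1/L$, and \eqref{eq-cz} gives $\epsilon\le C_M/L$.

For $t\ge t_*$, we have $a\ge L^{-2}/e$, and both $a$ and $b$ lie in $[e^{-\ell},e^\ell]$. We
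can therefore use \eqref{eq-slow} with $\theta=2\ell$ to replace $\tX$ by $X$. Since
$\|\eta\|_{L^\infty}\le a/L$, it follows from \eqref{eq-zeta} that
\begin{equation}\label{eq-close}
 \|\omega-a\Omega e_z\|_{L^\infty}\le Ca\,\frac{I+\ell}L,\qquad
 \|\sigma-a\Sigma\|_{L^\infty}\le Ca\ell .
\end{equation}
Lemma \ref{lm-model} and \eqref{eq-cz} now give $\epsilon\le C_Ma(I+\ell)$.

In both cases,
\[
 \dot I=\epsilon\le C_Ma(I+\ell)+C_M/L .
\]
Since $\int a\,dt\le K$, Gronwall's inequality yields $I\le C_M\ell<L^{1/2}$. This closes
the bootstrap, and it completes the proof of (i).

We have also shown that $\epsilon\le C_M(a\ell+1/L)$. As $\sigma(0,t)=La$, this and
\eqref{eq-vzbd} imply (ii). For (iii), choose $\rho\in(1,2)$ with $g(\rho)\ge\frac\pi2$, and
evaluate \eqref{eq-close} at $X_0=(re^{-L\rho},re^{-L\rho},0)$.
\end{proof}

\section{Proof of Theorem \ref{thm-main-1}}\label{sec-proof}

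Let $\bar s=\max\{s,\frac{11}4\}$. We construct $u_0$ in $H^{\bar s}$. By Theorem
\ref{thm-bkm}, its lifespans in $H^s$ and in $H^{\bar s}$ coincide. Fix $M\ge100$ with
\begin{equation}\label{eq-M}
 (3-\bar s)M\ge26,\qquad (1-\alpha)M\ge21 ,
\end{equation}
and let $n_0$ be sufficiently large in terms of $M$. For $n\ge n_0$ we put $L_n=M^n$. We
denote by $\ell_n$, $r_n$, $\Phi_n$, $\cA_n$ the objects of Section \ref{sec-column} with
$L=L_n$.

The $n$-th column is described in the frame
\[
 (x,y,z)=(x_3,x_1,x_2)\ \text{ for even }n,\qquad (x,y,z)=(x_3,x_2,x_1)\ \text{ for odd }n .
\]
Thus $y$ and $z$ are exchanged from one generation to the next. The second frame is
negatively oriented. Computing curls in it reverses the sign of all vorticities and
changes nothing else.

Let $\delta_{n_0-1}=\delta_{n_0}=0$, and let $\delta_n=ML_n$ for $n>n_0$. Note that
$\delta_{n-1}\le L_n$. In the $n$-th frame, we define
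\[
 \phi_n(X)=e^{-\delta_n-\delta_{n-1}}\,
 \Phi_n\big(e^{-\delta_n-\delta_{n-1}}x,\ e^{\delta_{n-1}}y,\ e^{\delta_n}z\big).
\]
This is the function $\phi$ of \eqref{eq-vort} with $a(0)=e^{-\delta_n}$ and
$b(0)=e^{-\delta_{n-1}}$. With $\bP$ denoting the Leray projection, our initial velocity is
\begin{equation}\label{eq-data}
 u_0=\sum_{n\ge n_0}\bP(\phi_ne_3).
\end{equation}

\begin{lemma}\label{lm-data}
The series \eqref{eq-data} converges in $H^{\bar s}\cap C^{1,\alpha}$. Its sum is symmetric,
smooth away from the origin, and has compactly supported vorticity.
\end{lemma}

\begin{proof}
Let $n>n_0$, and write $L=L_n$, $r=r_n$. The support of $\phi_n$ has volume at most
$8r^2e^{-10L}\le r^2$. A derivative of $\Phi_n$ costs a factor $e^{4L}/r$ in each of the
first two variables, and a factor $e^{11L}=e^{L-ML}/r$ in the third. Hence
\[
 \|\nabla^k\phi_n\|_{L^\infty}\le C_k\,e^{-ML}\,r\,(e^{5L}/r)^k .
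\]
By interpolation and \eqref{eq-M},
\begin{align*}
 \|\phi_n\|_{H^{\bar s}}&\le Ce^{-ML}r^2(e^{5L}/r)^{\bar s}\le Ce^{((\bar s-3)M+25)L}\le Ce^{-L},\\
 \|\phi_n\|_{C^{1,\alpha}}&\le Ce^{-ML}r\,(e^{5L}/r)^{1+\alpha}\le Ce^{((\alpha-1)M+20)L}\le Ce^{-L}.
\end{align*}
The projection $\bP$ is bounded on $H^{\bar s}\cap C^{1,\alpha}$ and preserves symmetry. By
\eqref{eq-box}, the $\phi_n$ are supported in the disjoint shells $\cA_n$, which shrink to
the origin. So the vorticity of $u_0$ has compact support and is smooth away from the
origin. By elliptic regularity, $u_0$ is smooth away from the origin as well.
\end{proof}

Let $u$ be the maximal solution with initial velocity \eqref{eq-data}. It is symmetric by
uniqueness, so $u$ and $\omega$ vanish at the origin. Let $\omega_n$ be the solution of
\eqref{eq-vort} with initial value $\nabla\times(\phi_ne_3)$, and let $v_n=\cB\omega_n$.
Then $\omega=\sum_n\omega_n$, and the supports of the $\omega_n$ remain disjoint. Locally
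in time, $\omega_n$ is the product of $\omega$ and a smooth cutoff, so it is continuous with
values in $H^{7/4}$.

In the $n$-th frame, we write
\[
 \nabla v_n(0,t)=\diag(-\mu_n-\nu_n,\mu_n,\nu_n),\qquad
 \Lambda_n(t)=\sum_{n_0\le k<n}\nabla v_k(0,t).
\]
We define $a_n$ and $b_n$ by
\[
 \frac{\dot a_n}{a_n}=(\Lambda_n)_{zz},\quad a_n(0)=e^{-\delta_n},\qquad
 \frac{\dot b_n}{b_n}=(\Lambda_n)_{yy},\quad b_n(0)=e^{-\delta_{n-1}} .
\]
Then $a_{n_0}=b_{n_0}=1$, and the exchange of $y$ and $z$ gives
\begin{equation}\label{eq-rec}
 a_{n+1}=e^{\delta_{n-1}-\delta_{n+1}}\,b_n\exp\Big(\int_0^t\mu_n\Big),\qquad
 b_{n+1}=a_n\exp\Big(\int_0^t\nu_n\Big).
\end{equation}
Let $\tau_n(t)=\int_0^ta_n$. Let $t_n$ be the first time in $[0,T^*)$ at which
$a_n\ge L_n^{-2}$, with $t_n=\infty$ if there is none.

The next lemma shows that three rough bounds on all the columns imply the hypotheses of
Proposition \ref{prop-column} for each of them.

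\begin{lemma}\label{lm-induction}
Let $0<T<T^*$. Suppose that on $[0,T]$, for every $n\ge n_0$,
\begin{equation}\label{eq-global}
 \tau_n\le K,\qquad \supp\omega_n\subset\cA_n,\qquad \|\omega_n\|_{L^\infty}\le e^{L_n}.
\end{equation}
Then Proposition \ref{prop-column} applies to every $\omega_n$ on $[0,T]$, with
$(L,a,b)=(L_n,a_n,b_n)$. Moreover, on $[0,T]$,
\begin{equation}\label{eq-antau}
 a_n\le M^{n^2},\qquad \tau_n\le M^2+1 .
\end{equation}
If $t_{n+1}\le T$, then
\begin{equation}\label{eq-order}
 t_n<t_{n+1},\qquad \tau_n(t_n)\le1,\qquad \tau_n(t_{n+1})\ge2 .
\end{equation}
\end{lemma}

\begin{proof}
Note first that $T=\tau_{n_0}(T)\le K$.

We begin with (H3) for $W=u-v_n$. The vorticity $\sum_{k<n}\omega_k$ is bounded by
$e^{L_{n-1}}$ and vanishes for $|X|<e^{-2L_n}$. The kernel of $\nabla^2\cB$ is
$O(|X|^{-4})$. So on the ball $|X|\le e^{-5L_n}$, the field $U=\sum_{k<n}v_k$ satisfies
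\[
 |\nabla^2U|\le Ce^{L_{n-1}+2L_n}\le\tfrac12e^{3L_n},\qquad
 |\nabla U-\Lambda_n|\le e^{-2L_n}.
\]
The vorticity $\sum_{k>n}\omega_k$ is supported in $|X|\le e^{-5L_{n+1}}$, at distance at
least $\frac12e^{-2L_{n+1}}$ from $\cA_n$. Since the flow preserves volume, its $L^1$ norm
is at most $\sum_{k>n}e^{L_k}r_k^2\le e^{-2ML_{n+1}}$. The first two derivatives of its
velocity are therefore bounded on $\cA_n$ by $Ce^{(8-2M)L_{n+1}}$. This proves (H3) for
every $n$.

We prove (H1) and (H2) by induction. They are obvious for $n=n_0$. Suppose that they hold
for the columns $n_0,\dots,n$. By Proposition \ref{prop-column}(ii), $\mu_k$ and $\nu_k$ are
bounded below by $-L_k^{-1/2}$ for $k\le n$. By \eqref{eq-rec}, the logarithmic derivatives
of $a_{n+1}$ and $b_{n+1}$ are at least $-\sum_{k\ge n_0}L_k^{-1/2}\ge-1/K$. This is (H1)
for $n+1$.

Let $\Gamma_k$ be the supremum over $[0,T]$ of $\max\{1,\dot a_k/a_k,\dot b_k/b_k\}$.
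Integrating $\dot a_k\le\Gamma_ka_k$, we get
\[
 a_k\le1+\Gamma_k\tau_k\le2K\Gamma_k .
\]
For $k\le n$ we have $\mu_k\le2L_ka_k+1$ and $\nu_k\le1$, and thus
\[
 \Gamma_{k+1}\le(4KL_k+2)\Gamma_k\le L_k^2\Gamma_k .
\]
Since $\Gamma_{n_0}=1$, it follows that $\Gamma_k\le M^{k(k-1)}$ and $a_k\le M^{k^2}$ for
$k\le n+1$. By \eqref{eq-rec}, we also have
\begin{equation}\label{eq-ba}
 \tfrac12a_n\le b_{n+1}\le2a_n .
\end{equation}
Hence $a_{n+1},b_{n+1}\le e^{\ell_{n+1}}$, because $\ell_{n+1}=M^{(n+1)/4}$ and $n_0$ is large.

Suppose next that $t_{n+1}\le T$. Recall that $\delta_{n+1}=M^2L_n$ and
$\delta_{n-1}\le L_n$. At time $t_{n+1}$, \eqref{eq-rec} and Proposition
\ref{prop-column}(ii) give
\[
 2L_n\tau_n+1\ge\int_0^{t_{n+1}}\mu_n\ge\delta_{n+1}-\delta_{n-1}-\ell_n-2\log L_{n+1}
 \ge(M^2-2)L_n .
\]
So $\tau_n(t_{n+1})\ge2$. As $\tau_n\le KL_n^{-2}\le1$ up to time $t_n$, we obtain
\eqref{eq-order}. For $t\ge t_{n+1}$, it follows that $a_n\ge L_n^{-2}/e$. Then
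\eqref{eq-ba} gives $b_{n+1}\ge e^{-\ell_{n+1}}$. This proves (H2) for $n+1$ and completes
the induction.

It remains to bound $\tau_n$. Using \eqref{eq-rec}, $a_{n+1}\le e^{\ell_{n+1}}$ and
$b_n\ge e^{-\delta_{n-1}-1}$, we find
\[
 (L_n-L_n^{\frac12})\,\tau_n-1\le\int_0^t\mu_n\le M^2L_n+\ell_{n+1}+1 .
\]
For large $n_0$, this implies $\tau_n\le M^2+1$.
\end{proof}

We can now prove Theorem \ref{thm-main-1}. We first claim that \eqref{eq-global} holds on
all of $[0,T^*)$.

On each compact subinterval of $[0,T^*)$, the gradient $\nabla u$ is bounded. Along
trajectories, $|X|$ and $|\omega|$ therefore change by at most a factor $2$ in a short time
that does not depend on the trajectory. On the same subinterval,
\begin{equation}\label{eq-Lambda}
 \sup_n|\Lambda_n(t)|\le C\int|\omega(X,t)|\,|X|^{-3}\,dX
\end{equation}
is bounded, because $\omega$ is H\"older continuous, has compact support and vanishes at
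the origin. So the $a_n$ are bounded there, uniformly in $n$.

Now suppose that \eqref{eq-global} holds up to some time $T<T^*$. Then at time $T$ we have,
for all $n$,
\[
 \tau_n\le M^2+1,\qquad \supp\omega_n\subset\{e^{-(M+17)L_n}\le|X|\le e^{-7L_n}\},\qquad
 \|\omega_n\|_{L^\infty}\le5e^{\ell_n}.
\]
For $T>0$ this follows from Lemma \ref{lm-induction} and Proposition \ref{prop-column}(i),
and for $T=0$ from \eqref{eq-box} and \eqref{eq-init}. By the previous paragraph,
\eqref{eq-global} then persists beyond $T$, for a time independent of $n$. The conditions
\eqref{eq-global} are closed in $T$, so the claim follows.

Since $t=\tau_{n_0}(t)\le K$ on $[0,T^*)$, we conclude that
\[
 T^*\le K<\infty .
\]
Every column is activated before $T^*$. Otherwise, by \eqref{eq-order}, only finitely many
would be activated. Proposition \ref{prop-column}(i) and \eqref{eq-antau} would then bound
$\|\omega\|_{L^\infty}$ on $[0,T^*)$, contrary to Theorem \ref{thm-bkm}. On the other hand,
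\eqref{eq-Lambda} shows that only finitely many columns are activated before any given
$T<T^*$. Hence $t_n\uparrow T^*$.

Let $t\in[t_n,t_{n+1}]$ with $n$ large. For $k>n$ we have $\tau_k(t)\le KL_k^{-2}$. So
Proposition \ref{prop-column}(i) gives
\[
 \int_0^t\|\omega\|_{L^\infty}\,d\tau\le\sum_{k\ge n_0}\big(4\tau_k(t)+Ke^{-L_k}\big)\le5Kn .
\]
By Proposition \ref{prop-column}(iii), $\|\omega\|_{L^\infty}\ge a_k$ on $[t_k,t_{k+1}]$. By
\eqref{eq-order}, each such interval contributes at least $1$ to the integral. Thus
\begin{equation}\label{eq-count}
 n-n_0\le\int_0^t\|\omega\|_{L^\infty}\,d\tau\le5Kn .
\end{equation}

Finally, let $\beta=s-\frac52$. By Proposition \ref{prop-column}(iii), we have
$|\omega(X_0,t)|\ge L_n^{-2}/e$ at a point with $|X_0|\le r_n$, whereas $\omega(0,t)=0$.
The Sobolev embedding gives, for large $n$,
\[
 \|u(t)\|_{H^s}\ge c_s[\omega(t)]_\beta\ge\frac{c_s}e\,L_n^{-2}\,e^{\beta ML_n}\ge\exp(e^n).
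\]
In view of \eqref{eq-count}, this proves \eqref{eq-main} with $c=1/(5K)$.
\qed

\begin{proof}[Proof of Corollary \ref{cor-smooth}]
The scaling $u\mapsto\lambda u(\cdot,\lambda t)$ preserves the range of the integral in
\eqref{eq-main} and multiplies the $H^s$ norm by $\lambda$. After decreasing $c$, we may
thus assume that the solution in Theorem \ref{thm-main-1} has $\|u_0\|_{H^s}\le\frac12$. Let
$T_0$ be its lifespan, and choose $T<T_0$ with $\int_0^T\|\omega\|_{L^\infty}d\tau=A-1$.

The rescaled partial sums of \eqref{eq-data} lie in every $H^k$ and converge to $u_0$ in
$H^s$. By Theorem \ref{thm-bkm}, the corresponding solutions eventually exist on $[0,T]$,
remain in every $H^k$ there, and converge to $u$ in $C([0,T];H^s)$. A sufficiently late one
has the required properties, with $c$ replaced by $c/2$.
\end{proof}

\section{The blowup rate}\label{sec-rate}

We turn to Theorem \ref{thm-main-2}. By \eqref{eq-count}, it suffices to show that
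$|\log(T^*-t_n)|$ is comparable to $n^2$ for large $n$.

For one direction, \eqref{eq-order} and \eqref{eq-antau} give
\[
 1\le\tau_n(t_{n+1})-\tau_n(t_n)\le M^{n^2}(T^*-t_n).
\]

For the other, let $A_n=a_n(t_{n+1})$. By (H1), we have $a_n\le eA_n$ before time $t_{n+1}$,
and $a_n\ge A_n/e$ after it. The first inequality and $\tau_n(t_{n+1})\ge2$ imply
$A_n\ge1/(2K)$. The second, with \eqref{eq-rec} and Proposition \ref{prop-column}(ii),
implies that for $t\ge t_{n+1}$,
\[
 \frac{\dot a_{n+1}}{a_{n+1}}=\frac{\dot b_n}{b_n}+\mu_n\ge\frac12L_na_n-1\ge\frac16L_nA_n .
\]
We multiply by $a_{n+1}$ and integrate over $[t_{n+1},t_{n+2}]$. By \eqref{eq-order},
\[
 A_{n+1}\ge\frac16L_nA_n\big(\tau_{n+1}(t_{n+2})-\tau_{n+1}(t_{n+1})\big)\ge\frac16M^nA_n .
\]
Since $M\ge100$, it follows that $A_n\ge e^{n^2}$ for large $n$. Therefore
\[
 T^*-t_{n+1}\le\frac e{A_n}\int_{t_{n+1}}^{T^*}a_n\,dt\le eKe^{-n^2}.
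\]

This proves \eqref{eq-rate}. If $(T^*-t)\|\omega(t)\|_{L^\infty}$ were bounded below near
$T^*$, the integral in \eqref{eq-rate} would grow at least like $|\log(T^*-t)|$. This gives
the last assertion of Theorem \ref{thm-main-2}.
\qed

\appendix

\section{Proof of Lemma \ref{lm-model}}

We start with the planar problem. Write $Y=(x,y)$, and let
\[
 \Omega_2(Y)=-\sgn(xy)f(p,q),\qquad \psi=\frac1{2\pi}\log|Y|*\Omega_2,\qquad
 \gamma=\partial_x\partial_y\Omega_2 .
\]
In each of the four quadrants, $\gamma\,dx\,dy=-f_{pq}\,dp\,dq$. Hence
$\|\gamma\|_{L^1}\le C$, uniformly in $L$, and $\int\gamma=0$.

Since $\partial_y\arctan(y/x)=\partial_x\log|Y|$ for $x\ne0$, an integration by parts in $y$
gives
\[
 \partial_x^2\psi=\frac1{2\pi}\arctan(y/x)*\gamma .
\]
Thus $\partial_x^2\psi$ and $\partial_y^2\psi=\Omega_2-\partial_x^2\psi$ are bounded by $C$.

For the mixed derivative, we have
\[
 \partial_x\partial_y\psi(Y)=\frac1{2\pi}\int\log\frac{|Y-Y'|}r\,\gamma(Y')\,dY'.
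\]
By continuity, we may assume $xy\ne0$. Let
\[
 d=\max\{|x|,|y|,|x'|,|y'|\}=re^{-L\min\{p,q,p',q'\}} .
\]
Then $|Y-Y'|\le3d$. If the maximum is attained by $|x|$ or $|x'|$, then
$|Y-Y'|\ge d(1-e^{-L|p-p'|})$, and similarly in the other case. Therefore
\[
 \Big|\log\frac{|Y-Y'|}d\Big|\le C+\big|\log(1-e^{-L|p-p'|})\big|+\big|\log(1-e^{-L|q-q'|})\big| .
\]
The integral of the right hand side against $|f_{pq}(p',q')|\,dp'dq'$ is bounded by $C$.
With $\rho=\min\{p,q\}$, we obtain
\[
 \partial_x\partial_y\psi(Y)=\frac{2L}\pi\iint\min\{\rho,p',q'\}\,f_{pq}(p',q')\,dp'dq'+O(1).
\]
The double integral vanishes for $\rho\le0$. For $\rho>0$, it equals
\[
 \int_0^\rho\iint_{p',q'>\theta}f_{pq}\,dp'dq'\,d\theta=\int_0^\rho f(\theta,\theta)\,d\theta
 =\frac\pi2\,S(\rho).
\]
Hence $\partial_x\partial_y\psi=LS(\min\{p,q\})+O(1)$.

We now pass to three dimensions. We have $\Omega=\Omega_2(Y)k(z)$, where $k=h(w)$ satisfies
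$0\le k\le1$ and $|k'|\le Ce^{11L}$. Moreover,
\[
 \cB(\Omega e_z)=(-\partial_y\Psi,\partial_x\Psi,0),\qquad \Psi=\Delta^{-1}\Omega .
\]
In the singular integral for $\nabla^2\Psi(X)$, we write $k(z')=k(z)+(k(z')-k(z))$.
Integrating the gradient of the Newtonian kernel in $z'$ produces the gradient of the planar
kernel. So the first term contributes $k(z)\nabla^2\psi(Y)$, where $\psi$ is regarded as a
function independent of $z$. The second term contributes at most
\[
 Ce^{11L}\int_{|Y'|\le2r}\int_\R\frac{|z-z'|}{|X-X'|^3}\,dz'\,dY'
 \le Ce^{11L}\int_{|Y'|\le2r}\frac{dY'}{|Y-Y'|}\le Ce^{11L}r\le C .
\]
Thus $\partial_x\partial_y\Psi=\Sigma+O(1)$, and all other second derivatives of $\Psi$ are
$O(1)$. This proves the lemma.
\qed

\end{document}
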